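\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ot}{\otimes}
\newcommand{\E}{E_\infty}
\newcommand{\W}[1]{W^{1,\infty}_0(#1)^N}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\BP}[1]{\medskip\noindent\textbf{Proof of #1.}}

\begin{document}

\title[Absolutely Minimizing Maps]{Absolutely Minimizing Maps: the Aronsson System without Regularity, and Existence in All Dimensions}
\author{Claude}
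\date{Autonomous unpublished manuscript}

\begin{abstract}
Katzourakis proved that $C^2$ Absolutely Minimizing Maps of a supremal functional solve the tangential Aronsson system. We extend this theorem to all Lipschitz absolute minimizers. For $C^2$ maps with $H_P$ of rank $n$ we derive the full system, and a condition which is also sufficient for convex Hamiltonians. We then prove that absolute minimizers $u:\Om\subset\R^n\to\R^N$ \emph{exist} for all $n,N\geq2$, all Lipschitz boundary data and all continuous, coercive, level-convex Hamiltonians invariant under orthogonal maps of the target. They are Baire generic at every energy level above the minimum. In the convex case, some global minimizer also minimizes on every open subset with negligible boundary. For the operator norm it can be chosen to minimize on every open subset, so vector-valued absolutely minimizing Lipschitz extensions always exist on bounded domains.
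\end{abstract}

\maketitle

\section{Introduction}

Let $\Om\subseteq\R^n$ be open and let $H=H(P,\eta,x)$ be a continuous Hamiltonian, where $P\in\R^N\ot\R^n$ and $\eta\in\R^N$. For a locally Lipschitz map $u:\Om\to\R^N$ we write
\[
H[u]:=H(Du,u,\cdot),\qquad \E(u,O):=\operatorname*{ess\,sup}_O H[u].
\]
We say that $u$ \emph{minimizes on} an open set $O$ if
\begin{equation}\label{min}
\E(u,O)\leq\E(u+\phi,O)\quad\text{for all }\phi\in\W O .
\end{equation}
Here $\W O$ consists of the Lipschitz maps $\R^n\to\R^N$ which vanish off $O$. Following Aronsson \cite{A}, $u$ is \emph{Absolutely Minimizing} if it minimizes on every open $O\Subset\Om$. The main theorem of Katzourakis \cite[Theorem 2.1]{K1} states that, when $H\in C^1$, such a map solves the \emph{tangential Aronsson system}
\begin{equation}\label{tan}
H_P(Du,u,\cdot)\,D\big(H[u]\big)=0,
\end{equation}
provided that it is of class $C^2$. The \emph{full} system, derived formally in \cite{K1} (see \cite{AK1} for the lower order terms), couples \eqref{tan} with
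\begin{equation}\label{nor}
H[u]\,[H_P]^\bot\big(\Div H_P-H_\eta\big)=0,
\end{equation}
where $[H_P]^\bot$ projects on the orthogonal complement of the range of $H_P$.

This theorem leaves three questions: whether the $C^2$ hypothesis can be removed, whether \eqref{nor} is necessary too, and whether Absolutely Minimizing Maps with given boundary values exist at all.

On the first two, the full system has been characterized by other variational principles \cite{K2,AK1}, and it has smooth solutions which do not minimize \cite{KS}. Divergence systems with measures are known for $C^1$ absolute minimizers \cite{AK2} and for global minimizers \cite{EY,KM}. Recently, Katzourakis \cite{K3} characterized nonsmooth minimizers by a variational inequality, and deduced Aronsson's equation from it for classical scalar solutions.

Existence is known when $N=1$ or $n=1$ \cite{J,BJW,AbK}. For $n,N\geq2$ it has remained open apart from special cases, even for the Euclidean norm $H=|P|$; see the recent account of Moser \cite[Section 2]{M}. For the operator norm $H=\|P\|$, the corresponding question concerns \emph{absolutely minimizing Lipschitz extensions}. These are known to exist for tree-valued maps \cite{NS} and, for vector-valued maps, in an approximate sense \cite{HL}. Sheffield and Smart \cite{SS} showed that they need not be unique, and proved existence of the stronger \emph{tight} extensions on finite graphs.

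In Section \ref{s2} we prove that \emph{every} Absolutely Minimizing Map solves \eqref{tan} in a viscosity sense (Theorem \ref{T1}). For $C^2$ maps with $H_P$ of rank $n$ we prove that \eqref{nor} holds as well, and we characterize absolute minimality when $H$ is convex (Theorem \ref{T2}).

In Section \ref{s3} we introduce \emph{taut curves}. A competitor of lower energy which agrees with $u$ on one curve of a family of taut curves, and at all their endpoints, agrees with $u$ on the whole family. This shows in particular that \eqref{nor} can fail without the rank condition.

In Section \ref{s4} we prove our main result (Theorem \ref{T3}): \emph{for $n,N\geq2$, Absolutely Minimizing Maps exist for all Lipschitz boundary data}. In fact they are uniformly dense among all Lipschitz maps with these data. The Hamiltonians allowed include $|P|$, $\|P\|$ and all Schatten norms, and may depend on $(\eta,x)$.

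In Section \ref{s5} we reach the least possible energy. For convex $H$ there is a global minimizer which minimizes on every open subset with Lebesgue null boundary (Theorem \ref{T4}). For the operator norm, no condition on the subset is needed (Theorem \ref{T5}). We have not been able to remove that condition for the Euclidean norm; see Remark \ref{open}.

Three tools are borrowed: the Baire category method \cite{DM}, the spirals of Nash \cite{N}, and the width functions of Alberti, Cs\"ornyei and Preiss \cite{ACP}. Croce, Katzourakis and Pisante \cite{CKP} already used the first to construct generalized solutions of the Aronsson system from first order equations. Since $H[u]=\mathrm{const}$ does not imply minimality \cite{KS}, we apply the method to a different property, a unique continuation principle for competitors.

\section{The Tangential and the Full Aronsson System for Absolutely Minimizing Maps.}\label{s2}

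\subsection{The Tangential System for Lipschitz Maps.}
The local energy
\[
h_u(x):=\lim_{r\to0}\E(u,B_r(x))
\]
is upper semicontinuous, and $H[u]\leq h_u$ a.e. Let $\mathcal Du(x)$ be the intersection over $r>0$ of the essential ranges of $Du$ on $B_r(x)$. This set is compact and nonempty, and $h_u(x)$ is the maximum of $H(\cdot,u(x),x)$ on it. Let $\mathcal Au(x)\subseteq\mathcal Du(x)$ be the set where the maximum is attained.

\begin{theorem}\label{T1}
Let $H\in C^1$ and let $u\in W^{1,\infty}_{loc}(\Om)^N$ be Absolutely Minimizing. If $\psi\in C^1(\Om)$ and $h_u-\psi$ has a local maximum at $x$, then
\begin{equation}\label{visc}
0\in\operatorname{conv}\big\{H_P(P,u(x),x)\,D\psi(x)\ :\ P\in\mathcal Au(x)\big\}.
\end{equation}
\end{theorem}

For $u\in C^1$, \eqref{visc} reads $H_P(Du(x),u(x),x)D\psi(x)=0$. For $u\in C^2$ the choice $\psi=H[u]$ gives \eqref{tan}. We use the quadratic variations of \cite{J,K1}, but on balls which have $x$ close to their boundary.

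\BP{Theorem \ref{T1}}
Suppose that \eqref{visc} fails. Then $D\psi(x)\neq0$; set $e:=D\psi(x)/|D\psi(x)|$. There are $\xi\in\R^N$ and $c>0$ with $\xi\cdot H_P(P,u(x),x)e\geq2c$ on $\mathcal Au(x)$. For small $r>0$ put
\[
y:=x-(1-r)re,\qquad B:=B_r(y),\qquad \phi(z):=\frac{(r^2-|z-y|^2)^+}{2r}\,\xi .
\]
Since $x\in B$, we have $\E(u,B)\geq h_u(x)$. Let $S:=\{z\in B:H[u](z)>h_u(x)-r^2\}$. For a.e.\ $z\in S$,
\[
\psi(z)-\psi(x)\geq h_u(z)-h_u(x)>-r^2 .
\]
Hence $e\cdot(z-y)\geq r-o(r)$, and so $(z-y)/r=e+o(1)$ as $r\to0$. By compactness, also $\dist(Du(z),\mathcal Au(x))=o(1)$. Both estimates are uniform for a.e.\ $z\in S$. As $D\phi=-\xi\ot(z-y)/r$ and $|\phi|\leq r|\xi|$ in $B$, we can fix $r$ so that
\[
H_P(Du,u,\cdot):D\phi+H_\eta(Du,u,\cdot)\cdot\phi\leq-c\quad\text{a.e.\ on }S.
\]
For small $t>0$ we get $H[u+t\phi]\leq H[u]-ct/2$ a.e.\ on $S$, and $H[u+t\phi]\leq h_u(x)-r^2/2$ a.e.\ on $B\setminus S$. This contradicts \eqref{min} on $B$.\qed

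\subsection{The Full System for Maps of Rank $n$.}
The next proof uses a duality argument in the spirit of \cite{EY,AK2,KM}.

\begin{theorem}\label{T2}
Let $\Om$ be connected, $H\in C^2$ and $u\in C^2(\Om)^N$. Set $A:=H_P(Du,u,\cdot)$ and $b:=H_\eta(Du,u,\cdot)$, and assume that $A$ has rank $n$ everywhere. If $u$ is Absolutely Minimizing, then
\begin{equation}\label{mu}
H[u]\text{ is constant, and }\Div(\mu A)=\mu b\text{ for some positive }\mu\in C^1(\Om).
\end{equation}
In particular $u$ solves both \eqref{tan} and \eqref{nor}. If $H$ is convex in $(P,\eta)$, then \eqref{mu} conversely implies that $u$ is Absolutely Minimizing.
\end{theorem}

\BP{Theorem \ref{T2}}
By \eqref{tan}, $H[u]$ is constant. Let $O\Subset\Om$ be a smooth connected domain. For $\phi\in C^1(\overline O)^N$ vanishing on $\p O$, set $\mathcal L\phi:=A:D\phi+b\cdot\phi$. By \eqref{min}, no $\mathcal L\phi$ is negative on all of $\overline O$. The Hahn--Banach theorem therefore gives a probability measure $\mu$ on $\overline O$ which annihilates every $\mathcal L\phi$. If $\rho$ is a smooth defining function of $O$, then $\mathcal L(\rho AD\rho)=|AD\rho|^2>0$ on $\p O$. Hence $\mu(O)>0$.

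In $O$ we have $\Div(\mu A)=\mu b$ in distributions. Multiplying by the $C^1$ left inverse of $A$ gives
\[
D\mu=\mu f,\qquad f:=(A^\top A)^{-1}A^\top(b-\Div A)\in C^0(\Om)^n .
\]
Thus $\mu\in BV_{loc}(O)$, and repeated use of Sobolev's embedding gives $\mu\in C^1(O)$. Integration along paths shows that $\mu$ is positive and is determined by $f$ up to a constant factor. Exhausting $\Om$ yields \eqref{mu}. Then $\Div A-b=-AD\mu/\mu$ lies in the range of $A$, which gives \eqref{nor}.

Conversely, for $O\Subset\Om$ and $\phi\in\W O$, convexity and \eqref{mu} give
\[
\int_O\mu\,\big(H[u+\phi]-H[u]\big)\geq\int_O\mu\,\mathcal L\phi=0 .
\]
Since $H[u]$ is constant, \eqref{min} follows.\qed

\section{Taut Curves and the Propagation of Coincidence.}\label{s3}

From now on $n,N\geq2$, the set $\Om$ is bounded, and $H$ is continuous on $(\R^N\ot\R^n)\times\R^N\times\overline\Om$. We assume:
\begin{enumerate}
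\item[(H1)] the sets $\{P:H(P,\eta,x)\leq\ell\}$ are convex;
\item[(H2)] $H(RP,\eta,x)=H(P,\eta,x)$ for all $R\in O(N)$;
\item[(H3)] $H(P,\eta,x)\to+\infty$ as $|P|\to\infty$, uniformly in $(\eta,x)$.
\end{enumerate}
By (H1) and (H2), $H(tP,\eta,x)\leq H(P,\eta,x)$ for $|t|\leq1$. If $w$ is Lipschitz on $\R^n$ and $U\subseteq\Om$ is open, then by (H3) the maps in $w+\W U$ with $\E(\cdot,U)\leq L$ are equi-Lipschitz on $\R^n$. We call $v$ \emph{$L$-strict in $U$} if $\E(v,V)<L$ for every open $V\Subset U$.

\subsection{Preliminaries.}
The following facts are standard.

\begin{lemma}\label{basic}
Let $U\subseteq\Om$ be open and let $v$ be Lipschitz.

\noindent{\rm(i)} If equi-Lipschitz maps $v_k$ tend uniformly to $v$ and $\limsup_k\E(v_k,U)\leq\ell$, then $\E(v,U)\leq\ell$.

\noindent{\rm(ii)} If $\E(v,U)\leq\ell$ and $c$ is a $C^1$ curve in $U$, then for a.e.\ $t$ there is a matrix $P$ with $(v\circ c)'(t)=Pc'(t)$ and $H(P,v(c(t)),c(t))\leq\ell$.

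\noindent{\rm(iii)} If $v$ is $L$-strict in $U$ and $K\subset U$ is compact, then $v$ is a uniform limit of $L$-strict maps in $v+\W U$ which are smooth near $K$.
\end{lemma}

\BP{Lemma \ref{basic}}
Fix $x_0\in U$ and $\e>0$. The set $C_\e:=\{P:H(P,v(x_0),x_0)\leq\ell+\e\}$ is compact and convex. On a small ball about $x_0$, it contains a.e.\ the values of $Dv_k$ for large $k$ in case (i), and those of $Dv$ in case (ii). This property passes to weak* limits, which gives (i) by the continuity of $H$. It also passes to mollifications, so $v(y)-v(y')\in C_\e(y-y')$ near $x_0$. Letting $\e\to0$ gives (ii) wherever $v\circ c$ is differentiable.

For (iii), take $v+\zeta(v*\varrho_\delta-v)$, with a mollifier $\varrho_\delta$ and a cut-off $\zeta\in C_c^\infty(U)$ equal to $1$ near $K$. Its gradient at $x$ is within $O(\delta)$ of an average of values of $Dv$ on $B_\delta(x)$. Now use (H1) and the continuity of $H$.\qed

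\subsection{Taut Curves.}

\begin{definition}
An \emph{$\ell$-competitor} of $u$ in $U$ is a map $v\in u+\W U$ with $H[v]\leq\ell$ a.e.\ on $\{v\neq u\}$. A smooth curve $c$ in $U$, near which $u$ is smooth, is \emph{$\ell$-taut} for $u$ if at each of its points $(u\circ c)'\neq0$ and
\[
|(u\circ c)'|>|Pc'|\quad\text{whenever }H(P,u(c),c)\leq\ell .
\]
\end{definition}

\begin{lemma}\label{taut}
Let $c:[0,1]^2\to U$ be smooth, and suppose that every curve $c_s:=c(s,\cdot)$ is $\ell$-taut for $u$. Let $v=u+\phi$ be an $\ell$-competitor of $u$.

\noindent{\rm(i)} There is $\delta>0$ such that, if $\phi\circ c_s$ vanishes at the ends of an interval and $|\phi\circ c_s|\leq\delta$ on it, then $\phi\circ c_s$ vanishes on that interval.

\noindent{\rm(ii)} If $\phi$ vanishes on $c_0$ and at both endpoints of every $c_s$, then $\phi\circ c\equiv0$.
\end{lemma}

\BP{Lemma \ref{taut}}
Primes denote $t$-derivatives. By compactness and (H3) there is $\gamma>0$ such that, on $[0,1]^2$,
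\[
|(u\circ c)'|\geq|Pc'|+\gamma\quad\text{whenever }H(P,\eta,c)\leq\ell\text{ and }|\eta-u(c)|\leq\gamma .
\]
Let $a:=(u\circ c)'/|(u\circ c)'|$, and choose $\delta\in(0,\gamma)$ with $\delta\max|a'|\leq\gamma/2$. Fix $s$ and put $y:=\phi\circ c_s$. For a.e.\ $t$ with $0<|y(t)|\leq\delta$, Lemma \ref{basic}(ii), applied in $\{v\neq u\}$, gives
\[
(a\cdot y)'\leq|Pc'|-|(u\circ c)'|+|a'||y|\leq-\gamma/2 .
\]
So $a\cdot y$ cannot vanish at both ends of an interval inside which $0<|y|\leq\delta$. This proves (i). In (ii), the continuous function $s\mapsto\max_t|\phi(c(s,t))|$ vanishes at $0$ and omits $(0,\delta]$. Hence it is zero.\qed

\begin{example}
Let $H=\frac12|P|^2$ and $u(x)=(\cos x_1,\sin x_1)^\top$. Segments parallel to $e_1$ are $\ell$-taut for every $\ell<\frac12=H[u]$. Translate a long segment in the direction $e_2$, starting outside a given bounded set $O$. Lemma \ref{taut}(ii), in a large ball, shows that $u$ minimizes on $O$. Thus $u$ is Absolutely Minimizing. However, $[Du]^\bot\Delta u=-u\neq0$, so the rank condition in Theorem \ref{T2} cannot be dropped.
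\end{example}

\section{Existence and Density of Absolutely Minimizing Maps.}\label{s4}

\subsection{The Existence Theorem.}
Let $g:\R^n\to\R^N$ be Lipschitz and let $U\subseteq\Om$ be open. We write $X^\circ_L(g,U)$ for the set of maps in $g+\W U$ which are $L$-strict in $U$, and $X_L(g,U)$ for its uniform closure. This closure is a compact metric space, and its elements satisfy $\E(u,U)\leq L$ by Lemma \ref{basic}(i). Set
\[
\Lambda(g,U):=\min\{\E(u,U):u\in g+\W U\}.
\]
The minimum is attained, by the same lemma. Clearly $X^\circ_L(g,U)\neq\emptyset$ for all $L>\Lambda(g,U)$.

\begin{theorem}\label{T3}
Let $n,N\geq2$, let $\Om\subset\R^n$ be bounded and open, and assume {\rm(H1)--(H3)}. Let $g$ be Lipschitz and suppose that $X^\circ_L(g,\Om)\neq\emptyset$, for instance that $L>\Lambda(g,\Om)$. Then a dense $G_\delta$ subset of $X_L(g,\Om)$ consists of Absolutely Minimizing Maps with $h_u\equiv L$ in $\Om$.

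In particular, Absolutely Minimizing Maps with boundary values $g$ exist, and they are uniformly dense in $g+\W\Om$.
\end{theorem}

We deduce this from the following unique continuation principle.

\begin{proposition}\label{UC}
Suppose that $X^\circ_L(g,U)\neq\emptyset$. Every $u$ in a dense $G_\delta$ subset of $X_L(g,U)$ has this property: if $\ell<L$ and an $\ell$-competitor of $u$ agrees with $u$ on a ball $B\subset U$, then it agrees with $u$ on the component of $U$ containing $B$.
\end{proposition}

The proof joins $B$ to a given point by a thin set on which a small perturbation makes the gradient almost zero. In that set there is room to create a family of taut curves.

\subsection{Flattening a Map along a Thin Connected Set.}
The function in the next lemma is a width function in the sense of \cite{ACP}.

\begin{lemma}\label{width}
Let $V\subseteq\R^n$ be open and connected, $p,q\in V$, $|e|=1$ and $\e>0$. There are $f,\theta\in C^\infty_c(V)$ and a connected open set $V'\subseteq V$ containing $p$ and $q$ such that
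\[
|f|\leq\e,\qquad|Df-\theta e|\leq\e,\qquad0\leq\theta\leq1,\qquad\theta=1\text{ on }V'.
\]
\end{lemma}

\BP{Lemma \ref{width}}
Let $\kappa:=\e/4$ and $\nu_\pm:=e\pm\kappa e'$, where $e'\perp e$ is a unit vector. The hyperplanes $\nu_\pm^\perp$ together span $\R^n$. Hence $p$ and $q$ are joined by a polygonal path $\Gamma\subset V$ which lies in finitely many hyperplanes $\{\nu_j\cdot x=c_j\}$, with $1\leq j\leq m$ and $\nu_j\in\{\nu_+,\nu_-\}$. Fix $\zeta\in C_c^\infty(V)$ with $0\leq\zeta\leq1$ and $\zeta=1$ near $\Gamma$. For $r>0$ let $S:=\bigcup_j\{|\nu_j\cdot x-c_j|<r\}$.

Call a Lipschitz curve $\sigma:(-\infty,T]\to\R^n$ admissible if $\sigma'\cdot e=1$ and $|\sigma'-e|\leq1/(2\kappa)$ a.e. Then $\nu_j\cdot\sigma'\geq1/2$, so $\sigma$ spends time at most $4mr$ in $S$. Define
\[
f_0(x):=\sup\big\{|\sigma^{-1}(S)|-s\ :\ s\geq0,\ \sigma\text{ is admissible and ends at }x+se\big\}.
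\]
Then $0\leq f_0\leq4mr$. For $t>0$ and $y\perp e$ we claim that
\[
0\leq f_0(x+te)-f_0(x)\leq t,\qquad|f_0(x+y)-f_0(x)|\leq2\kappa|y|,
\]
and that $f_0(x+te)-f_0(x)=t$ if $[x,x+te]\subset S$.

A curve which competes for $x+te$ also competes for $x$, with $s+t$ in place of $s$. This gives the upper bound $t$. Now take a curve ending at $x+se$. If $s\geq t$, it competes for $x+te$ with $s-t$ in place of $s$. If $s<t$, prolong it straight to $x+te$. In both cases its value does not decrease, and it increases by $t$ when $[x,x+te]\subset S$. Finally, prolonging the curve by the vector $y+2\kappa|y|e$ gives $f_0(x+y)\geq f_0(x)-2\kappa|y|$. The claim follows.

Let $f_1$ be a mollification of $f_0$, at a scale so small that $Df_1\cdot e=1$ near $\Gamma$. Put $f:=\zeta f_1$ and $\theta:=\zeta\,Df_1\cdot e$. Then $|f|\leq4mr$ and $|Df-\theta e|\leq2\kappa+4mr\max|D\zeta|$. Take $r$ small, and let $V'$ be a thin connected neighbourhood of $\Gamma$.\qed

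\begin{lemma}\label{flat}
Let $V$ be bounded, open and connected, let $p,q\in V$ and $\e>0$, and let $w$ be smooth near $\overline V$. There are $w_1\in w+C_c^\infty(V)^N$ and a connected open set $V'\subseteq V$ containing $p$ and $q$ such that
\[
|w_1-w|\leq\e\ \text{ and }\ \min_{0\leq t\leq1}|Dw_1-tDw|\leq\e\ \text{ in }V,\qquad|Dw_1|\leq\e\ \text{ in }V'.
\]
\end{lemma}

\BP{Lemma \ref{flat}}
Choose an integer $m>2\max_{\overline V}|Dw|/\e$. Let $i_1,\dots,i_{mn}$ run cyclically through $1,\dots,n$. Put $J_0:=I$ and $J_k:=J_{k-1}-\frac1me_{i_k}\ot e_{i_k}$, so that $J_{mn}=0$. Every matrix on a segment $[J_{k-1},J_k]$ is within operator norm $1/m$ of some $tI$ with $0\leq t\leq1$.

Starting with $V_0:=V$, apply Lemma \ref{width} in $V_{k-1}$, with direction $e_{i_k}$ and tolerance $\e'$, to obtain $f_k$, $\theta_k$ and $V_k$. Set $V':=V_{mn}$ and $w_1:=w-\frac1m\sum_kf_kD_{i_k}w$. Then
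\[
Dw_1=Dw\Big(I-\frac1m\sum_k\theta_k\,e_{i_k}\ot e_{i_k}\Big)+O(\e'),
\]
with a constant depending only on $n$ and $\|w\|_{C^2(\overline V)}$. On $V_{k-1}\setminus V_k$ we have $\theta_j=1$ for $j<k$ and $\theta_j=0$ for $j>k$, so the bracket lies on $[J_{k-1},J_k]$. On $V'$ it vanishes. Take $\e'$ small.\qed

\subsection{Construction of a Family of Taut Curves.}
We shall use the homogeneity lemma \cite[\S4]{Mi}: any point of a connected manifold without boundary can be moved to any other by a compactly supported smooth isotopy. We also use that a compact polygonal arc does not disconnect a connected open subset of $\R^n$, $n\geq2$.

\begin{lemma}\label{finger}
Let $w\in X^\circ_L(g,U)$, $\ell<L$ and $\e>0$. Let the ball $B$ and the point $q$ lie in the same component of $U$. There is $u\in X^\circ_L(g,U)$ with $|u-w|\leq\e$ such that every $\ell$-competitor of $u$ which agrees with $u$ on $B$ also agrees with $u$ at $q$.
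\end{lemma}

\BP{Lemma \ref{finger}}
We may assume that $q\notin B$. Let $V\Subset U$ be a connected open set containing $q$ and the centre $p$ of $B$. By Lemma \ref{basic}(iii) we may assume that $w$ is smooth near $\overline V$. Increasing $\ell$ only strengthens the assertion, so we may also assume that $H[w]<\ell$ on $\overline V$.

Fix $\ell_1\in(\ell,L)$. Choose $\gamma\in(0,\e)$ such that, for $x\in\overline V$ and $|\eta-w(x)|\leq\gamma$,
\begin{align}
H(P,\eta,x)\leq\ell\ &\Longrightarrow\ H(P,w(x),x)<\ell_1,\label{A}\\
H(P,w(x),x)\leq\ell_1,\ |P'-P|\leq5\gamma\ &\Longrightarrow\ H(P',\eta,x)<L.\label{B}
\end{align}
Let $w_1$ and $V'$ be given by Lemma \ref{flat} with tolerance $\gamma/2$.

\smallskip\noindent\emph{Step 1: the curves.}
Let $Q:=[0,1]^2$. There is a diffeomorphism $\Phi=\Phi(s,t,z)$ from a neighbourhood of $Q\times\{0\}\subset\R^2\times\R^{n-2}$ onto an open subset of $V'$ such that $c(s,t):=\Phi(s,t,0)$ satisfies
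\begin{equation}\label{sides}
c(0,t),\ c(s,0),\ c(s,1)\in B\quad(0\leq s,t\leq1),\qquad c(1,\tfrac12)=q .
\end{equation}
Indeed, start with a similarity which maps $Q\times\{0\}$ into $B\cap V'$. Remove the three indicated sides of the image square from $V'$. In the remaining connected set, move the midpoint of the fourth side to $q$ by the homogeneity lemma. We write $\tau:=\p_tc/|\p_tc|$.

\smallskip\noindent\emph{Step 2: a covector field.}
For a unit vector $a\in\R^N$ let
\[
K(x):=\{\omega\in\R^n:H(a\ot\omega,w(x),x)<\ell_1\}.
\]
This set is convex, contains $0$, and does not depend on $a$. If $H(P,w(x),x)<\ell_1$, then $P^\top a\in K(x)$. This follows from (H1) and (H2), because $a\ot P^\top a=\frac12(P+RP)$ with $R=2a\ot a-I\in O(N)$. On $Q$ define the upper semicontinuous function
\[
\rho:=\max\{|P\tau|\ :\ H(P,\eta,c)\leq\ell\text{ for some }\eta\text{ with }|\eta-w(c)|\leq\gamma\}.
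\]
By \eqref{A}, at each point of $Q$ some $\omega\in K(c)$ satisfies $\omega\cdot\tau=\rho$: take $\omega=P^\top a$, where $P$ is maximal and $a\cdot P\tau=|P\tau|$. The conditions $\omega\in K(c)$ and $\omega\cdot\tau>\rho-\gamma$ are convex in $\omega$ and open in $(s,t)$. A partition of unity therefore gives a smooth field satisfying both. Adding $3\gamma\tau$ to it, we obtain a smooth field $\omega$ on $Q$ with
\begin{equation}\label{omega}
\dist(\omega,K(c))\leq3\gamma,\qquad\omega\cdot\tau>\rho+2\gamma>0 .
\end{equation}

\smallskip\noindent\emph{Step 3: a phase function.}
Let $(\alpha,\beta,\vartheta):=D\Phi^\top\omega\in\R\times\R\times\R^{n-2}$ on $Q\times\{0\}$. Then $\beta>0$. Extend $\alpha/\beta$ to a function $b\in C_c^\infty(\R^2)$, and solve
\[
\p_s\psi_0=b\,\p_t\psi_0,\qquad\psi_0(0,t)=t,
\]
by characteristics. The solution is smooth, and $\p_t\psi_0>0$. Put $\lambda:=\p_t\psi_0/\beta$ and $\psi:=\psi_0+\lambda\,\vartheta\cdot z$. The gradient of $\psi$ in the variables $(s,t,z)$ equals $\lambda(\alpha,\beta,\vartheta)$ on $Q\times\{0\}$. Regarding $\lambda$ and $\psi$ as functions of $x=\Phi(s,t,z)$, we thus have $D\psi/\lambda=\omega$ on $c(Q)$. By \eqref{omega}, there is a neighbourhood $V''\Subset V'$ of $c(Q)$ on which $\lambda>0$ and $\dist(D\psi/\lambda,K(x))<4\gamma$.

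\smallskip\noindent\emph{Step 4: the spiral.}
Take $\chi\in C_c^\infty(V'')$ with $0\leq\chi\leq1$ and $\chi=1$ on $c(Q)$, and set
\[
u:=w_1+\frac{\chi}{k\lambda}\,(\cos k\psi,\sin k\psi,0,\dots,0)^\top .
\]
Let $a_k:=(-\sin k\psi,\cos k\psi,0,\dots,0)^\top$. For large $k$ we have $|u-w|\leq\gamma$ and
\begin{equation}\label{spiral}
\big|Du-a_k\ot\chi D\psi/\lambda\big|\leq\gamma\quad\text{in }V''.
\end{equation}
Since $\chi D\psi/\lambda$ is within $4\gamma$ of $K(x)$, \eqref{B} gives $H[u]<L$ in $V''$. In $V\setminus V''$, the matrix $Du=Dw_1$ is within $\gamma$ of some $tDw$ with $0\leq t\leq1$, so \eqref{B} applies again. As $u-w\in C_c^\infty(V)^N$, we conclude that $u\in X_L^\circ(g,U)$.

On $c(Q)$, \eqref{omega} and \eqref{spiral} give $|Du\,\tau|\geq\omega\cdot\tau-\gamma>\rho$. Since $|u-w|\leq\gamma$, every curve $c(s,\cdot)$ is $\ell$-taut for $u$. The assertion follows from \eqref{sides} and Lemma \ref{taut}(ii).\qed

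\subsection{The Category Argument.}
\mbox{}

\BP{Proposition \ref{UC}}
Fix $\ell<L$, $\delta>0$, and a ball $B$ and a point $q$ in the same component of $U$. Let $F$ be the set of $u\in X_L(g,U)$ which have an $\ell$-competitor $v$ with $v=u$ on $B$ and $|v(q)-u(q)|\geq\delta$.

The set $F$ is closed. Indeed, let $u_k\in F$ tend to $u$, with competitors $v_k$. Since $Dv_k=Du_k$ a.e.\ on $\{v_k=u_k\}$, we have $\E(v_k,U)\leq L$. So a subsequence of $v_k$ tends uniformly to some $v\in u+\W U$. Each compact subset of $\{v\neq u\}$ lies in $\{v_k\neq u_k\}$ for large $k$. By Lemma \ref{basic}(i), $v$ is an $\ell$-competitor of $u$, and the other two conditions pass to the limit.

By Lemma \ref{finger}, $F$ has empty interior. Remove from $X_L(g,U)$ the countably many sets $F$ with rational data $\ell,\delta,B,q$, and apply Baire's theorem.\qed

\BP{Theorem \ref{T3}}
Let $u$ be as in Proposition \ref{UC}, with $U=\Om$. Suppose that $O\Subset\Om$, $\phi\in\W O$ and $\ell:=\E(u+\phi,O)<\E(u,O)$. Then $\ell<L$, and $u+\phi$ is an $\ell$-competitor. It agrees with $u$ on the open set $\Om\setminus\overline O$, which meets every component of $\Om$. Hence $\phi=0$, a contradiction.

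If $h_u(x)<L$ at some $x$, then adding a small bump near $x$ gives an $\ell$-competitor, with $\ell<L$, which violates Proposition \ref{UC}. So $h_u\equiv L$. Finally, every map in $g+\W\Om$ belongs to $X_L^\circ(g,\Om)$ for large $L$.\qed

\begin{remark}
Take $H=|P|$ and $g=0$. For every $L>0$ there are Absolutely Minimizing Maps of energy $L$ which vanish on $\p\Om$. Thus, when $n,N\geq2$, absolute minimizers satisfy no maximum principle and need not be global minimizers. The class is also not closed under uniform limits.
\end{remark}

\section{The Least Energy Level and Optimal Lipschitz Extensions.}\label{s5}

\subsection{Global Minimizers which Minimize on Subdomains.}
In view of the last remark, we now require minimality on $\Om$ itself.

\begin{theorem}\label{T4}
In addition to {\rm(H1)--(H3)}, let $H$ be convex in $(P,\eta)$. For every Lipschitz $g$ there is $u\in g+\W\Om$ which minimizes on every open $O\subseteq\Om$ with $|\Om\cap\p O|=0$. In particular, $u$ minimizes on $\Om$ and on all Lipschitz subdomains.
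\end{theorem}

\BP{Theorem \ref{T4}}
\emph{Step 1.} Let $w$ be Lipschitz, let $U\subseteq\Om$ be open, and put $\Lambda:=\Lambda(w,U)$. Let $S$ be the union of the open sets $\{x\in U:h_v(x)<\Lambda\}$ over all $v\in w+\W U$ with $\E(v,U)=\Lambda$. A sequence $v_1,v_2,\dots$ of these minimizers suffices to cover $S$. By convexity, $w_U:=\sum_j2^{-j}v_j$ is again a minimizer, and $h_{w_U}<\Lambda$ on $S$.

\smallskip\noindent\emph{Step 2.} Consider pairs $(w,G)$ with $w\in g+\W\Om$ and $G\subseteq\Om$ open. Let $\mathcal M(w,G)$ be the set of $u\in w+\W G$ with $\E(u,U)\leq\E(w,U)$ for every component $U$ of $G$. It is compact and contains $w$. Call the pair \emph{good} if $G$ contains every connected open $O\subseteq\Om$ on which some $u\in\mathcal M(w,G)$ fails to minimize. The pair $(g,\Om)$ is good.

Write $(w',G')\preceq(w,G)$ if $G'\subseteq G$ and $w'\in\mathcal M(w,G)$. Each component of $G'$ then lies in a component of $G$, so $\mathcal M(w',G')\subseteq\mathcal M(w,G)$. Hence $\preceq$ is a preorder. Every chain of good pairs has a good lower bound: take $w$ in the intersection of the nested compact sets $\mathcal M$, and let $G$ be the interior of the intersection of the open sets. By Zorn's lemma there is a minimal good pair $(w,G)$.

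\smallskip\noindent\emph{Step 3.} Let $U$ be a component of $G$, and let $\Lambda$, $S$ and $w_U$ be as in Step 1. We claim that $S=U$. With $G':=(G\setminus U)\cup S$ we have $(w_U,G')\preceq(w,G)$, so by minimality it suffices to show that $(w_U,G')$ is good.

Suppose that $u\in\mathcal M(w_U,G')$ fails to minimize on a connected open set $O$. Then $O$ lies in a component of $G$, and we need only consider the case $O\subseteq U$. There is $v\in u+\W O$ with $\E(v,O)<\E(u,O)\leq\Lambda$. The map equal to $v$ in $U$ and to $w$ elsewhere is then one of the minimizers of Step 1. Hence $O\subseteq S$, as required.

\smallskip\noindent\emph{Step 4.} By Step 3, for each component $U$ of $G$ the set $X^\circ_{\Lambda}(w,U)$, where $\Lambda=\Lambda(w,U)$, contains $w_U$. Choose $u_U\in X_{\Lambda}(w,U)$ as in Proposition \ref{UC}. Let $u:=u_U$ on each $U$, and $u:=w$ off $G$. The maps $u_U-w$ are equi-Lipschitz, so $u\in\mathcal M(w,G)$.

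Suppose that $u$ fails to minimize on an open $O\subseteq\Om$ with $|\Om\cap\p O|=0$. Then it fails on some component of $O$, whose boundary lies in $\p O$. So we may assume that $O$ is connected. Since $(w,G)$ is good, $O$ lies in a component $U$ of $G$. There is $v\in u_U+\W O$ with
\begin{equation}\label{last}
\ell:=\E(v,O)<\E(u_U,O)\leq\Lambda(w,U).
\end{equation}
This $v$ is an $\ell$-competitor of $u_U$ different from $u_U$. By Proposition \ref{UC}, $O$ is dense in $U$. Therefore $U\setminus O\subseteq\Om\cap\p O$ is null, and $\E(v,U)=\ell<\Lambda(w,U)$. This contradicts the definition of $\Lambda(w,U)$.\qed

\subsection{The Operator Norm.}
For $H=\|P\|$ a whole plane of directions can be taut at once. This allows us to treat all open subsets.

\begin{theorem}\label{T5}
Let $n,N\geq2$, let $\Om\subset\R^n$ be bounded and open, and let $H(P)=\|P\|$. Every Lipschitz map $g:\p\Om\to\R^N$ has a Lipschitz extension $u$ which minimizes on every open $O\subseteq\Om$. In particular,
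\[
\Lip(u,\overline O)=\Lip(u,\p O)\quad\text{for every open }O\subseteq\Om .
\]
\end{theorem}

\begin{proposition}\label{op}
Let $H=\|P\|$, let $U$ be connected, and suppose that $X_L^\circ(g,U)\neq\emptyset$. Every $u$ in a dense $G_\delta$ subset of $X_L(g,U)$ has this property: if $0\leq\ell<L$ and $v\neq u$ is an $\ell$-competitor of $u$, then $\E(v,U)\leq\ell$.
\end{proposition}

\BP{Proposition \ref{op}}
Fix $\ell\in[0,L)$, $\delta>0$, a segment $[p,q]\subset U$ and a point $z\in U\setminus[p,q]$. Let $F$ be the set of $u\in X_L(g,U)$ which have an $\ell$-competitor $v$ with
\[
|v(z)-u(z)|\geq\delta,\qquad|v(p)-v(q)|\geq\ell|p-q|+\delta .
\]
As before, $F$ is closed. A map outside all the sets $F$ with rational data has the stated property. So it suffices to approximate any $w\in X_L^\circ(g,U)$ by maps in $X_L^\circ(g,U)\setminus F$.

By the homogeneity lemma in $U\setminus[p,q]$, a prolongation of $[p,q]$ can be bent to pass through $z$. This gives a smooth embedded unit speed arc $\Gamma:[-r_0,T+r_0]\to U$ such that $\Gamma((0,T))$ contains $[p,q]$ and $z$. Let $K:=\Gamma([0,T])$ and $d:=\dist(\cdot,K)$. For $x$ near $K$, let $t(x)$ be the parameter of the nearest point of $\Gamma$. Then $t$ is smooth, $|x-\Gamma(t(x))|\leq d(x)$ and $|Dt|=1+O(d)$.

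We use the cut-off $\theta_r$ which equals $1$ for $d\leq r^2$, equals $\log(r/d)/\log(1/r)$ for $r^2\leq d\leq r$, and vanishes for $d\geq r$. It satisfies $d\,|D\theta_r|\leq1/\log(1/r)$.

Choose $\rho\in(\ell,L)$ with $\|Dw\|\leq\rho$ near $\Gamma$. The sphere of radius $\rho$ in $\R^N$ is connected, and its convex hull is the closed ball. Hence $(w\circ\Gamma)'$ is a weak* limit of smooth maps into this sphere. Integrating, we find for each $r>0$ a smooth curve $\sigma$ with $|\sigma'|=\rho$ and $|\sigma-w\circ\Gamma|\leq r^2$. Put
\[
w_1:=w+\theta_r\,(\sigma\circ t-w).
\]
Where $r^2\leq d\leq r$ we have $|\sigma\circ t-w|\leq Cd$, with $C$ independent of $r$. Therefore $\|Dw_1\|\leq\rho+o(1)$ on $\{d\leq r\}$ as $r\to0$. For small $r$, the map $w_1$ belongs to $X^\circ_L(g,U)$, is close to $w$, and equals $\sigma\circ t$ near $K$.

Choose smooth unit fields $m\perp\Gamma'$ and $\nu\perp\sigma'$. With $t=t(x)$, set
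\[
w_2(x):=\sigma(t)+\rho\,\big[(x-\Gamma(t))\cdot m(t)\big]\nu(t).
\]
Near $K$ we have $|w_2-w_1|\leq\rho d$. On $K$ we have $Dw_2=\sigma'\ot\Gamma'+\rho\,\nu\ot m$, which has norm $\rho$. So for small $r'$ the map $u:=w_1+\theta_{r'}(w_2-w_1)$ belongs to $X_L^\circ(g,U)$, is close to $w$, and equals $w_2$ near $K$.

On $K$, the matrix $Du$ multiplies all lengths in $\operatorname{span}\{\Gamma',m\}$ by $\rho>\ell$. Hence, for small $s_0$, every smooth immersed curve in the strip
\[
\Sigma:=\{\Gamma(t)+s\,m(t):0<t<T,\ |s|<s_0\}
\]
is $\ell$-taut for $u$.

Let $v=u+\phi$ be an $\ell$-competitor with $|v(p)-v(q)|>\ell|p-q|$. By Lemma \ref{basic}(ii), $\phi$ vanishes on a subset of $[p,q]$ of positive length, and so at two arbitrarily close points. By Lemma \ref{taut}(i), it vanishes on a nondegenerate segment of $[p,q]$. An isotopy of $\Sigma$ fixes the endpoints of this segment and moves its midpoint to $z$. Lemma \ref{taut}(ii) gives $\phi(z)=0$. Thus $u\notin F$.\qed

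\BP{Theorem \ref{T5}}
Recall Kirszbraun's theorem \cite{Ki}: a Lipschitz map from a subset of $\R^n$ to $\R^N$ extends to $\R^n$ with the same Lipschitz constant. Extend $g$ in this way and repeat the proof of Theorem \ref{T4}, choosing each $u_U$ by Proposition \ref{op}. For an arbitrary open $O$, \eqref{last} now gives $\E(v,U)\leq\ell<\Lambda(w,U)$ directly. So $u$ minimizes on every open $O\subseteq\Om$.

Comparison with a Kirszbraun extension of $u|_{\p O}$ gives $\|Du\|\leq\Lip(u,\p O)$ a.e.\ in $O$. A segment with ends in $\overline O$ either lies in $O$ or can be split at its first and last points on $\p O$. This gives $\Lip(u,\overline O)\leq\Lip(u,\p O)$.\qed

\begin{remark}\label{open}
For the Euclidean norm, Theorem \ref{T3} treats all open $O\Subset\Om$ at every energy above $\Lambda(g,\Om)$. It also does so at the energy $\Lambda(g,\Om)$ itself if some minimizer is $\Lambda(g,\Om)$-strict. Theorem \ref{T4} always attains the least energy, but leaves out subsets whose boundary has positive measure. We do not know whether these can be included for all data. Our methods do not give existence without (H2), nor existence of tight extensions in the sense of \cite{SS}.
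\end{remark}

\end{document}
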